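\documentclass[onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Hq}{\mathcal{H}_q}
\newcommand{\Fq}{\mathbb{F}_{q^2}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\PGU}{\operatorname{PGU}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Subcovers of the Hermitian Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with the question of which maximal curves are covered by the Hermitian curve $\Hq$. A monomial basis for the Riemann-Roch spaces of this Kummer extension allows functions of moderate degree to be extended from the curve to the plane. From this we obtain two criteria. First, a curve is not covered if it has equations of small degree relative to its genus. Second, every separable covering of degree at most $q/3+1$ is Galois. It follows that the Suzuki curves over $\mathbb{F}_\ell$ with $\ell\geqslant 32$ and the Ree curves with $\ell\geqslant 27$ are not covered by any Hermitian curve. It also follows that the curves of Garcia--G\"uneri--Stichtenoth, Beelen--Montanucci, Skabelund and Garcia--Stichtenoth which were known not to be Galois covered by $\Hq$ are not covered by it at all.
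\end{abstract}

\begin{IEEEkeywords}
Maximal curve, Hermitian curve, Kummer extension, Suzuki curve, Ree curve.
\end{IEEEkeywords}

\section{Introduction}

\IEEEPARstart{M}{aximal} curves over $\Fq$ are the curves of genus $g$ with $q^2+1+2gq$ rational points, the largest number allowed by the Hasse--Weil bound. They give long algebraic geometric codes, and the basic example is the Hermitian curve $\Hq$. By a remark attributed to Serre~\cite{Lachaud}, every curve covered by $\Hq$ over $\Fq$ is again maximal. The quotients of $\Hq$ by groups of automorphisms therefore supply many examples~\cite{GSX}, and it is natural to ask which maximal curves are subcovers of $\Hq$.

Giulietti and Korchm\'aros~\cite{GK} found the first maximal curves that are not. They compared two bounds for the degree of a covering: a lower bound from counting rational points and an upper bound from the Hurwitz formula. Further examples were obtained in the same way in~\cite{FG,TTT}. In all of these examples $q$ is a cube.

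For many other curves the two bounds are compatible, and only Galois coverings have been excluded, by means of the subgroups of $\PGU(3,q)$. Garcia and Stichtenoth~\cite{GS} did this for the curve $\eta^7=\xi^9-\xi$ over $\mathbb{F}_{3^6}$, and Giulietti, Montanucci and Zini~\cite{GMZ} extended their result to an infinite family. The curves of Garcia, G\"uneri and Stichtenoth~\cite{GGS} were treated by Duursma and Mak~\cite{DM} and in~\cite{GMZ}. Similar results hold for the curves of Beelen and Montanucci~\cite{BM} and for those of Skabelund~\cite{Sk,GMQZ}. Montanucci and Zini~\cite{MZ} excluded Galois coverings of the Suzuki curve over $\mathbb{F}_8$ and of the Ree curve over $\mathbb{F}_3$, the latter result being due to Rains and Zieve. To our knowledge, it has remained open whether these curves, and the Suzuki and Ree curves in general, are covered by the Hermitian curve.

The Hermitian curve is a Kummer extension of the line, and its Riemann-Roch spaces are well understood~\cite{St,MMP}. Hu and Yang~\cite{HY} described such spaces for a large class of Kummer extensions. Their bases consist of monomials that are indexed by a set of lattice points and have distinct valuations at one totally ramified place, so that dimensions and gaps can be read from the lattice set. Weierstrass semigroups have since been computed for more general Kummer extensions and for a tower~\cite{ZZ,YH}.

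In this paper, we apply the classical one-point basis on $\Hq$, which has the same form, to coverings. For the first $q$ multiples of a line section of $\Hq$ the lattice set is a full triangle. Functions of moderate degree on $\Hq$ therefore extend to the plane, and so do the relations between them. Extending the coordinates of a subcover gives a criterion (Theorem~\ref{thm:criterion}) which excludes the Suzuki curves over $\mathbb{F}_\ell$ for $\ell\geqslant 32$ and the Ree curves for $\ell\geqslant 27$. Extending the norm of a linear form shows that every separable covering of degree at most $q/3+1$ is Galois (Theorem~\ref{thm:galois}). Hence a subcover of genus at least $3q/2-2$ is a quotient of $\Hq$. Together with one direct computation, this removes the word ``Galois'' from the results of~\cite{GS,GMZ,DM,BM,GMQZ} quoted above. In particular, there is a maximal curve not covered by $\Hq$ whenever $q=p^f\neq 8$ and $f$ is not a power of two. We do not decide the two smallest cases considered in~\cite{MZ}.

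Two further ideas come from elsewhere. That pencils of small degree on a smooth plane curve are cut out by curves of small degree is classical; see~\cite{CK,Laz}. The form in two sets of variables used in Section~\ref{sec:galois} is modelled on polarization in complex analysis~\cite{Web}, and Theorem~\ref{thm:galois} is an analogue of Rudin's theorem on proper maps from the ball~\cite{Rud}. A related Hermitian form occurs in the embedding theorem of Korchm\'aros and Torres~\cite{KT}.

Section~\ref{sec:pre} fixes the notation and states the results that we quote. Section~\ref{sec:bases} relates Riemann-Roch spaces to forms on the plane. The two criteria are proved in Sections~\ref{sec:lift} and~\ref{sec:galois}, and they are applied in Section~\ref{sec:examples}.

\section{Preliminary results on coverings of curves}\label{sec:pre}

Let $q$ be a power of a prime $p$ and let $k$ be an algebraic closure of $\mathbb{F}_p$. Curves are smooth, projective and geometrically irreducible, and a system of equations stands for its smooth model. Points are taken over $k$. For a divisor $D$ we write $\LL(D)$ for its Riemann-Roch space over $k$.

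The Hermitian curve $\Hq$ is the smooth plane curve
\[
y^{q+1}=x^q+x
\]
of degree $n:=q+1$. Its genus is $q(q-1)/2$. We put $F:=k(x,y)$, denote the point at infinity by $P_\infty$, and set $H:=nP_\infty$. The divisor $(n-3)H$ is canonical. For $q\geqslant 3$ the automorphism group of $\Hq$ over $k$ is $\PGU(3,q)$. It is defined over $\Fq$ and is transitive on the $\Fq$-rational points~\cite{HKT}.

A curve $X$ over $\Fq$ is \emph{covered} by $\Hq$ if there is a nonconstant morphism $\varphi:\Hq\to X$ over $\Fq$. It is \emph{Galois covered} if $\varphi$ can be chosen to be Galois. A morphism of inseparable degree $p^a$ is the composite of the map $(x,y)\mapsto(x^{p^a},y^{p^a})$ from $\Hq$ to itself with a separable morphism. So we may always assume that $\varphi$ is separable, over $\Fq$ or over $k$. If $\varphi$ has degree $d$ and $X$ has genus $g$, then the Hurwitz formula gives
\begin{equation}\label{eq:hurwitz}
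d(2g-2)\leqslant n(n-3)=(q+1)(q-2).
\end{equation}

The known results on Galois coverings that we need are collected below. Here $\ell$ is a prime power.

\begin{thm}\label{thm:known}
Each of the following curves is maximal over $\Fq$, has the stated genus $g$, and is not Galois covered by $\Hq$.
\begin{enumerate}
\item \textup{(\cite{GGS,DM,GMZ})} For $q=\ell^\nu\neq 8$ with $\nu\geqslant 3$ odd, the curve
\[
\eta^{\ell+1}=\xi^\ell+\xi,\qquad \zeta^{(q+1)/(\ell+1)}=\eta^{\ell^2}-\eta,
\]
with $2g=(\ell^2-1)q-\ell^2(\ell-1)$.
\item \textup{(\cite{BM})} For $q=\ell^\nu$ with $\ell\geqslant 3$ and $\nu\geqslant 5$ odd, the curve
\[
\eta^{\ell+1}=\xi^{\ell+1}-1,\qquad \zeta^{(q+1)/(\ell+1)}=\eta\,\frac{\xi^{\ell^2}-\xi}{\xi^{\ell+1}-1},
\]
with the same genus as in 1).
\item \textup{(\cite{Sk,GMQZ})} Skabelund's cyclic cover of the Suzuki curve, with $\ell=2^{2s+1}\geqslant 8$, $q=\ell^2$ and $2g=(\ell-2)q+\ell$, and his cyclic cover of the Ree curve, with $\ell=3^{2s+1}\geqslant 27$, $q=\ell^3$ and $2g=(\ell-2)q+\ell$.
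\item \textup{(\cite{GS,GMZ})} For $q=\ell^3$ with $\ell\geqslant 3$, the curve $\eta^{\ell^2-\ell+1}=\xi^{\ell^2}-\xi$, with $2g=(\ell^2-1)(\ell^2-\ell)$.
\end{enumerate}
\end{thm}

We also use Bertini's irreducibility theorem, which holds in every characteristic.

\begin{thm}[\cite{Jou}]\label{thm:bertini}
Let $S$ be an irreducible variety over $k$ and let $S\to\PP^2$ be a dominant morphism. Then the preimage of a general line is irreducible.
\end{thm}

Finally, let $K/k$ be a function field. The height of a nonzero vector $a=(a_i)$ over $K$ is
\[
\hgt(a):=-\sum_{\fP}\min_i v_{\fP}(a_i),
\]
where $\fP$ runs over the places of $K$. It is unchanged by scaling and by automorphisms of $K/k$, and it is positive unless $a$ is proportional to a constant vector. Raising the entries to the $q$-th power multiplies it by $q$. If the entries of a nonzero vector $b$ are the values at $(a,a')$ of forms over $k$ of bidegree $(\alpha,\beta)$, then
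\begin{equation}\label{eq:height}
\hgt(b)\leqslant\alpha\hgt(a)+\beta\hgt(a').
\end{equation}

\section{Bases for Riemann-Roch spaces and forms on the plane}\label{sec:bases}

We use homogeneous coordinates $z=(z_0,z_1,z_2)$ with $x=z_1/z_0$ and $y=z_2/z_0$, and we identify points with coordinate vectors. Put
\[
\la z,w\ra:=z_2w_2-z_0w_1-z_1w_0,\qquad \bar z:=(z_0^q,z_1^q,z_2^q).
\]
This bilinear form is symmetric and nondegenerate, and $\Hq$ has the equation $\Psi(z):=\la z,\bar z\ra=0$. Let $\Phi(P):=\bar{\bar P}$ be the Frobenius map over $\Fq$. For $P\in\Hq$ we set
\[
T_P:=\Big\{z\in k^3~\Big|~\la z,\bar P\ra=0\Big\}.
\]
This is the tangent line at $P$, and distinct points have distinct tangent lines.

\begin{prop}\label{prop:tangent}
The following assertions hold.
\begin{enumerate}
\item The line $T_P$ cuts out the divisor $qP+\Phi(P)$. Hence, for an effective divisor $D$, the form $\prod_{P\in D}\la z,\bar P\ra$ cuts out $qD+\Phi(D)$.
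\item Let $P=(1,a,b)\in\Hq$ and $V_P:=(0,b^q,1)$. Then $P$ and $V_P$ span $T_P$, the function $s=y-b$ is a local parameter at $P$, and
\[
(1,x,y)\equiv P+sV_P\pmod{s^q}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
The line $T_{P_\infty}$ is $z_0=0$, which cuts out $nP_\infty$. For $P=(1,a,b)$ the line $T_P$ is $x=b^qy-a^q$, and on it
\[
y^{q+1}-x^q-x=(y-b)^q(y-b^{q^2}).
\]
This proves the first assertion. The second follows from the identity $(x-a)^q+(x-a)=b^qs+bs^q+s^{q+1}$.
\end{proof}

Consider the lattice point set
\[
\Omega_m:=\Big\{(i,j)~\Big|~i\geqslant 0,~0\leqslant j\leqslant q,~(q+1)i+qj\leqslant m\Big\}.
\]
The first assertion below is the classical one-point case of the bases in~\cite{MMP,HY}.

\begin{prop}\label{prop:basis}
The monomials $x^iy^j$ with $(i,j)\in\Omega_m$ form a basis of $\LL(mP_\infty)$. For $0\leqslant e\leqslant q$, the map $G\mapsto G(1,x,y)$ is a bijection from the forms of degree $e$ onto $\LL(eH)$. In particular, every effective divisor equivalent to $eH$ is cut out by a form of degree $e$, which is unique up to a scalar.
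\end{prop}
\begin{proof}
The affine curve is smooth, so the functions with no pole outside $P_\infty$ are spanned by the $x^iy^j$ with $i\geqslant 0$ and $0\leqslant j\leqslant q$. Their pole orders $(q+1)i+qj$ are distinct, which gives the basis. For $m=en$ the last inequality in $\Omega_m$ reads $n(i+j)-j\leqslant ne$. Since $j<n$, it is equivalent to $i+j\leqslant e$. Thus $\Omega_{en}$ is the full triangle $i,j\geqslant 0$, $i+j\leqslant e$.
\end{proof}

\begin{cor}\label{cor:gap}
At any point of $\Hq$, a nonzero form of degree $e<q$ has order either at most $e$ or at least $q$.
\end{cor}
\begin{proof}
At an affine point $P$, the form $G$ is congruent modulo $s^q$ to the polynomial $G(P+sV_P)$, whose degree in $s$ is at most $e$. At $P_\infty$ the monomials of degree $e$ have the distinct orders $n(e-i-j)+j$.
\end{proof}

The next lemma is the classical statement on pencils mentioned in the Introduction. We include a proof that is valid in characteristic $p$.

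\begin{lem}\label{lem:extend}
Let $D$ be the pole divisor of a nonconstant function $f\in F$, and suppose that $\delta:=\deg(D)$ satisfies $4\delta<n^2-1$. Then there is a form $G_0$ of degree $e$ that vanishes on $D$ but not on $\Hq$, where
\[
e<n/2\qquad\text{and}\qquad e(n-e)\leqslant\delta.
\]
If $G_0$ cuts out $D+Z$, then every element of $\LL(D)$ is the restriction of $G/G_0$ for a form $G$ of degree $e$ that vanishes on $Z$.
\end{lem}
\begin{proof}
Put $i=\lfloor(n-3)/2\rfloor$ and $j=n-3-i$, and suppose that $\LL(iH-D)=\LL(jH-D)=0$. If $a$ and $fa$ both lie in $\LL(jH)$, then $a\in\LL(jH-D)$. So $\LL(jH)+f\LL(jH)$ is a direct sum inside $\LL(jH+D)$. Proposition~\ref{prop:basis} and the Riemann-Roch Theorem give
\[
(j+1)(j+2)\leqslant jn+\delta-\frac{n(n-3)}{2}.
\]
Equivalently,
\[
\delta\geqslant\frac{(i+1)(i+2)}{2}+\frac{(j+1)(j+2)}{2}.
\]
By convexity the right side is at least $(n^2-1)/4$, a contradiction. Hence the least $e$ with $\LL(eH-D)\neq 0$ satisfies $e<n/2$.

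Choose a form $G_0$ of degree $e$ that cuts out $D+Z$ with $Z\geqslant 0$. Multiplication by $G_0(1,x,y)$ sends $\LL(D)$ into $\LL(eH-Z)$, which proves the last assertion. In particular $f=G_1/G_0$ on $\Hq$. The forms $G_0$ and $G_1$ are coprime, since otherwise $f$ would have a denominator of smaller degree, and any denominator vanishes on $D$. Their intersection scheme contains $Z$. Thus $en-\delta=\deg(Z)\leqslant e^2$ by B\'ezout's theorem.
\end{proof}

\section{The lifting of relations}\label{sec:lift}

In this section we show that the extended functions keep all their relations of small degree.

\begin{lem}\label{lem:relations}
Let $t\geqslant 2$ be an integer. Let $D$ be the pole divisor of a nonconstant function on $\Hq$, and suppose that
\[
\delta:=\deg(D)<(n^2-1)\frac{t-1}{t^2}.
\]
Then any $f_1,\cdots,f_r\in\LL(D)$ are the restrictions of rational functions $g_1,\cdots,g_r$ on $\PP^2$ with the following property. If a polynomial $R$ over $k$ of degree at most $t+1$ satisfies $R(f_1,\cdots,f_r)=0$, then $R(g_1,\cdots,g_r)=0$.
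\end{lem}
\begin{proof}
Since $(t-1)/t^2\leqslant 1/4$, Lemma~\ref{lem:extend} applies. We keep its notation and take $g_i=G_i/G_0$, where $G_i$ has degree $e$ and vanishes on $Z$. The form
\[
\Gamma:=G_0^{t+1}R(g_1,\cdots,g_r)
\]
has degree $(t+1)e$ and vanishes on $\Hq$. Suppose that $\Gamma\neq 0$, and write $\Gamma=\Psi^j\Gamma'$ with $\Psi\nmid\Gamma'$. Then $1\leqslant j\leqslant t$, because $e<n$.

Let $P$ have multiplicity $\mu>0$ in $Z$. Take $\Psi$ and a local parameter $s$ of $\Hq$ as formal coordinates of the plane at $P$, and give them the weights $\mu$ and $1$. Each of $G_0,\cdots,G_r$ lies in the ideal $(\Psi,s^\mu)$, so it has weighted order at least $\mu$. Hence $\Gamma'$ has weighted order at least $(t+1-j)\mu$. It follows that the divisor cut out by $\Gamma'$ is at least $(t+1-j)Z$. Comparing degrees, we get
\[
n\big((t+1)e-jn\big)\geqslant(t+1-j)(en-\delta),
\]
that is, $(t+1-j)\delta\geqslant jn(n-e)$. In particular $t\delta\geqslant n(n-e)$.

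If $e\leqslant n/t$, this inequality gives $\delta\geqslant n^2(t-1)/t^2$. If $n/t<e<n/2$, the same bound follows from $\delta\geqslant e(n-e)$. In both cases the hypothesis is contradicted.
\end{proof}

Our first criterion follows.

\begin{thm}\label{thm:criterion}
Let $X$ be a curve of genus $g$ over $k$, let $E$ be the pole divisor of a nonconstant function on $X$, and let $f_1,\cdots,f_r\in\LL(E)$. Suppose that, for some integer $t\geqslant 2$, the following conditions hold.
\begin{enumerate}
\item $2g-2\geqslant\dfrac{t^2}{t-1}\deg(E)$.
\item The functions $f_1,f_2$ are not both constant, and they satisfy an irreducible equation $\Theta=0$ that defines a curve of positive genus.
\item In every extension field of $k$, each solution $(g_1,\cdots,g_r)$ of the relations of degree at most $t+1$ among $f_1,\cdots,f_r$ satisfies $\Theta(g_1,g_2)=0$.
\end{enumerate}
Then there is no nonconstant morphism $\Hq\to X$ over $k$, for any power $q$ of $p$.
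\end{thm}
\begin{proof}
Let $\varphi:\Hq\to X$ be separable of degree $d$, and put $D=\varphi^*E$. By~\eqref{eq:hurwitz} and the first condition,
\[
\deg(D)=d\deg(E)\leqslant n(n-3)\frac{t-1}{t^2}<(n^2-1)\frac{t-1}{t^2}.
\]
Apply Lemma~\ref{lem:relations} to the functions $f_i\circ\varphi$. The resulting functions $g_1,g_2$ on $\PP^2$ are not both constant, and $\Theta(g_1,g_2)=0$. Restricting them to a general line gives a nonconstant map from $\PP^1$ to a curve of positive genus. This is impossible by L\"uroth's theorem.
\end{proof}

\section{Coverings of small degree}\label{sec:galois}

Throughout this section, $\varphi:\Hq\to X$ is a separable morphism over $\Fq$ of degree $d=e+1$, where $1\leqslant e\leqslant q/3$. In particular $q\geqslant 3$ and $d<q$. For a divisor $D$ on $\Hq$ we write $[D]:=\varphi^*\varphi_*D$. Thus $[P]$ is the fibre through $P$, and $\Phi([P])=[\Phi(P)]$.

Let $F':=\varphi^*k(X)$ and let $K$ be a Galois closure of $F/F'$. Choose automorphisms $\sigma_0=1,\sigma_1,\cdots,\sigma_e$ of $K/F'$ that induce the $d$ embeddings of $F$ over $F'$, and put
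\[
Z_i:=(1,\sigma_i(x),\sigma_i(y))\in K^3.
\]
These are distinct points of $\PP^2(K)$. For a polynomial $B$ over $k$, we denote by $\bar B$ the polynomial obtained by raising each coefficient to the $q$-th power.

We first extend the norm of a linear form to the plane.

\begin{prop}\label{prop:norm}
There exist a form $B(z,w)$ over $k$ of bidegree $(e,e)$, a function $u\in F^*$ and a constant $c\in k^*$ such that
\begin{align}
B(Z_0,w)&=u\prod_{i=1}^e\la Z_i,w\ra,\label{eq:split}\\
B(z,w)&=c\,\bar B(w,z).\label{eq:sym}
\end{align}
\end{prop}
\begin{proof}
For nonzero $w\in k^3$, let $E_w$ be the divisor cut out by the line $\la\cdot,w\ra=0$. The function $\la Z_0,w\ra$ has divisor $E_w-H$. Its norm to $F'$ is $\prod_{i=0}^e\la Z_i,w\ra$, which has divisor $[E_w]-[H]$ on $\Hq$. The fibre $[P_\infty]$ is stable under $\Phi$, so Proposition~\ref{prop:tangent} provides a function $u$ with divisor $[H]-dH$. Then $u\prod_{i=0}^e\la Z_i,w\ra$ lies in $\LL(dH)$ for every $w$, and so do its coefficients as a polynomial in $w$. By Proposition~\ref{prop:basis} there is a form $N(z,w)$ of bidegree $(d,d)$ such that
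\[
N(Z_0,w)=u\prod_{i=0}^e\la Z_i,w\ra,
\]
and $N(\cdot,w)$ cuts out $[E_w]$ for every $w\neq 0$.

Let $P\in\Hq$. We have $N(P,w)=0$ exactly when the line $\la\cdot,w\ra=0$ contains a point of $[P]$. So $N(P,\cdot)\neq 0$, and this form is proportional to $\prod_{P'\in[P]}\la P',\cdot\ra$ whenever $[P]$ is reduced.

Now write $P=\Phi(Q)$. The form $N(\cdot,\bar Q)$ cuts out $q[Q]+\Phi([Q])$. By Propositions~\ref{prop:tangent} and~\ref{prop:basis}, it is a nonzero multiple of $\prod_{Q'\in[Q]}\la\cdot,\bar Q'\ra$. Raising the coefficients to the $q$-th power shows that $\bar N(\cdot,P)$ is a nonzero multiple of $\prod_{P'\in[P]}\la\cdot,P'\ra$.

Therefore, for $z\in\Hq$, the ratio $N(z,w)/\bar N(w,z)$ is independent of $w$. It is a function on $\Hq$ with no zeros and no poles, hence a constant $c$. As $d\leqslant q$, we conclude that $N(z,w)=c\bar N(w,z)$ identically.

Finally, a general line $\la\cdot,w\ra=0$ meets $\Hq$ in $q+1>d$ distinct points, and $N(\cdot,w)$ vanishes at all of them. So it vanishes on the line. Hence $\la z,w\ra$ divides $N$, and $B:=N/\la z,w\ra$ has the required properties.
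\end{proof}

Equation~\eqref{eq:split} says that $B(z,\cdot)$ splits into linear factors when $z$ lies on $\Hq$. The main step is to pass from the curve to its tangent lines. We state this step now and prove it after drawing the conclusion.

\begin{lem}\label{lem:key}
For all but finitely many $P\in\Hq$, we have $[P]=P+P_1+\cdots+P_e$ with distinct points, and there are linear isomorphisms $A_i:T_P\to T_{P_i}$ such that
\[
B(z,w)=\prod_{i=1}^e\la A_iz,w\ra\qquad\text{for all }z\in T_P,~w\in k^3.
\]
\end{lem}

\begin{thm}\label{thm:galois}
Every separable morphism $\varphi:\Hq\to X$ over $\Fq$ of degree at most $q/3+1$ is Galois.
\end{thm}
\begin{proof}
We may assume that the degree is at least $2$. The set of $z$ for which $B(z,\cdot)$ is zero or a product of linear forms is closed. By Lemma~\ref{lem:key} it contains infinitely many lines, so it is the whole plane. By~\eqref{eq:split}, the form $B(z,\cdot)$ is squarefree for some $z$, and hence for general $z$. Using~\eqref{eq:sym}, we see that $B(\cdot,w)$ is a product of $e$ distinct linear forms for general $w$.

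Let $B_0$ be an irreducible factor of $B$, of bidegree $(a,b)$. For $P$ as in Lemma~\ref{lem:key}, the restriction of $B_0$ to $T_P\times k^3$ is, up to a scalar, a product of some of the irreducible forms $\la A_iz,w\ra$. Thus $a=b\geqslant 1$. Consider the closed set
\[
S:=\Big\{(z,z')\in\PP^2\times\PP^2~\Big|~B_0(z,w)=0\text{ whenever }\la z',w\ra=0\Big\}.
\]
For each such $P$ it contains one of the curves $\{(z,A_iz)\mid z\in T_P\}$, whose two projections are the lines $T_P$ and $T_{P_i}$. Some irreducible component $S_0$ of $S$ contains infinitely many of these curves. Both projections $S_0\to\PP^2$ are then surjective.

The variety
\[
I:=\Big\{(z,z',w)\in S_0\times\PP^2~\Big|~\la z',w\ra=0\Big\}
\]
is a $\PP^1$-bundle over $S_0$. Its image under $(z,z',w)\mapsto(z,w)$ is closed, lies in the hypersurface $B_0=0$, and contains a line above every $z$. So the image is the whole hypersurface. By Theorem~\ref{thm:bertini}, applied to the second projection of $S_0$, the fibre of $I$ over a general $w$ is irreducible. The image of this fibre is the curve $B_0(\cdot,w)=0$, which consists of $a$ distinct lines. Hence $a=b=1$.

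We have shown that $B(z,w)=\prod_{i=1}^e\la M_iz,w\ra$ for matrices $M_i$ over $k$. Comparing with~\eqref{eq:split}, we find that, after reordering, $Z_i$ is proportional to $M_iZ_0$. So $\sigma_i(x)$ and $\sigma_i(y)$ lie in $F$, and $F/F'$ is Galois. Its group is a subgroup of $\PGU(3,q)$, which is defined over $\Fq$. Thus $\varphi$ is Galois over $\Fq$.
\end{proof}

It remains to prove Lemma~\ref{lem:key}. Let $\nabla_zB$ be the vector of forms for which $\la\nabla_zB,v\ra$ is the derivative of $B$ with respect to $z$ in the direction $v$. We define $\nabla_wB$ in the same way. The bound $3e\leqslant q$ is used in the following lemma.

\begin{lem}\label{lem:gradient}
For all but finitely many $P\in\Hq$ and every $P'\in[P]-P$, there is a vector $\Lambda$ of three linear forms such that
\[
\nabla_wB(z,\bar P)=\Lambda(z)\prod_{P''\in[P]-P-P'}\la z,\bar P''\ra\qquad\text{for all }z\in T_{P'}.
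\]
\end{lem}
\begin{proof}
Put $G(w):=\nabla_zB(Z_0,w)$, a vector of forms of degree $e$ over $K$. Let $W\in\PP^2(K)$ lie on exactly $\kappa\geqslant 2$ of the lines $\la Z_i,w\ra=0$ with $1\leqslant i\leqslant e$. We claim that the entries of $G$ vanish at $W$ to order at least $\kappa-1$.

The derivation $\partial=d/dy$ of $F$ extends to $K$, and $\partial Z_0=(0,y^q,1)$. The vectors $Z_0$ and $\partial Z_0$ span the orthogonal complement of $\bar Z_0$. By Euler's formula and the chain rule,
\[
\la G(w),Z_0\ra=eB(Z_0,w),\qquad \la G(w),\partial Z_0\ra=\partial\big(B(Z_0,w)\big),
\]
where $\partial$ acts on the coefficients. By~\eqref{eq:split} and the product rule, both right sides vanish at $W$ to order at least $\kappa-1$.

Let $\gamma\in K^3$ be a Taylor coefficient of $G$ at $W$ of order $j\leqslant\kappa-2$, that is, the value at $W$ of a Hasse derivative of order $j$. By the previous paragraph, $\gamma$ is orthogonal to $Z_0$ and $\partial Z_0$. So it is a multiple of $\bar Z_0$. On the other hand, its entries are the values at $(Z_0,W)$ of forms over $k$ of bidegree $(e-1,e-j)$.

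All the $Z_i$ have the same height $\Delta>0$. The point $W$ has coordinates that are bilinear in two of them, so $\hgt(W)\leqslant 2\Delta$. If $\gamma\neq 0$, then~\eqref{eq:height} gives
\[
q\Delta=\hgt(\gamma)\leqslant(e-1)\Delta+2(e-j)\Delta\leqslant(3e-1)\Delta,
\]
contrary to $3e\leqslant q$. This proves the claim.

Now fix $i$ with $1\leqslant i\leqslant e$ and restrict to the line $\la Z_i,w\ra=0$. There the product
\[
\Pi_i(w):=\prod_{1\leqslant j\leqslant e,\ j\neq i}\la Z_j,w\ra
\]
is a nonzero binary form of degree $e-1$. Its zeros are points $W$ as above, each with multiplicity $\kappa-1$. By the claim,
\[
G(w)\equiv\Lambda_i(w)\Pi_i(w)\pmod{\la Z_i,w\ra}
\]
for a vector $\Lambda_i$ of linear forms over $K$. For all but finitely many $P$, this congruence can be reduced at a place of $K$ above $P$, and $Z_0,\cdots,Z_e$ reduce to the distinct points of $[P]$. We obtain
\[
\nabla_zB(P,w)\equiv\Lambda_0(w)\prod_{P''\in[P]-P-P'}\la P'',w\ra\pmod{\la P',w\ra}
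\]
with $\Lambda_0$ linear over $k$. Raising the coefficients to the $q$-th power and applying~\eqref{eq:sym} gives the assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\fP$ be a place of $K$ above $P$. After discarding finitely many fibres, we may assume the following:
\begin{itemize}
\item $\fP$ is unramified over $X$, and $u$ is a unit at $\fP$;
\item the $Z_i$ are regular at $\fP$, and their values $P_0=P,P_1,\cdots,P_e$ are distinct;
\item $\varphi(P)$ is not $\Fq$-rational;
\item Lemma~\ref{lem:gradient} holds at every $P_i$.
\end{itemize}
The third condition shows that $\Phi(P_i)\notin[P]$. Hence $P_j\notin T_{P_i}$ for $j\neq i$, by Proposition~\ref{prop:tangent}.

We expand at $\fP$ in powers of $s=y-y(P)$. The same proposition gives
\begin{equation}\label{eq:expand}
Z_0\equiv P+sV_P,\qquad Z_i\equiv P_i+s_iV_{P_i}\pmod{s^q},
\end{equation}
where $s_i=\sigma_i(y)-y(P_i)$ is also a local parameter at $\fP$. In particular $\la Z_i,\bar P_i\ra\equiv 0\pmod{s^q}$.

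Fix $i\geqslant 1$. Differentiating~\eqref{eq:split} with respect to $w$ at $w=\bar P_i$, we get
\[
\nabla_wB(P+sV_P,\bar P_i)\equiv\Big(u\prod_{1\leqslant j\leqslant e,\ j\neq i}\la Z_j,\bar P_i\ra\Big)Z_i\pmod{s^q}.
\]
The scalar in parentheses is a unit of $k[[s]]$. Now apply Lemma~\ref{lem:gradient} at the point $P_i$, with $P$ in the role of $P'$. It shows that the left side is a scalar polynomial in $s$ times $U_i+sU_i'$, for some $U_i,U_i'\in k^3$. Therefore
\[
Z_i\equiv c_i(s)(U_i+sU_i')\pmod{s^q}
\]
with a unit $c_i(s)$. Comparing the terms of order $0$ and $1$ with~\eqref{eq:expand}, we see that $U_i,U_i'$ is a basis of $T_{P_i}$.

Put
\[
C(s,w):=B(P+sV_P,w),\qquad \Pi(s,w):=\prod_{i=1}^e\la U_i+sU_i',w\ra.
\]
By~\eqref{eq:split}, $C$ is congruent modulo $s^q$ to a unit of $k[[s]]$ times $\Pi$. So, for a second set of variables $w'$, the polynomial
\[
C(s,w)\Pi(s,w')-C(s,w')\Pi(s,w)
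\]
is divisible by $s^q$. Its degree in $s$ is at most $2e<q$, so it is zero. The factors $\la U_i+sU_i',w\ra$ are irreducible and involve $w$. Hence $\Pi(s,w)$ is coprime to $\Pi(s,w')$ and divides $C(s,w)$. Since $\Pi$ has degree exactly $e$ both in $s$ and in $w$, the quotient is a nonzero constant, which we absorb into $U_1$ and $U_1'$. The maps defined by $A_iP=U_i$ and $A_iV_P=U_i'$ then have the required property.
\end{proof}

We finish the section by restating Theorem~\ref{thm:galois} in terms of the genus.

\begin{cor}\label{cor:genus}
Let $q\geqslant 3$, and let $X$ be a curve over $\Fq$ whose genus $g$ satisfies
\begin{equation}\label{eq:genus}
(q+4)(2g-2)>3(q+1)(q-2).
\end{equation}
This holds in particular if $2g\geqslant 3q-4$. If $X$ is covered by $\Hq$, then it is Galois covered by $\Hq$.
\end{cor}
\begin{proof}
By~\eqref{eq:hurwitz} and~\eqref{eq:genus}, a separable covering has degree $d<(q+4)/3$. Hence $3d\leqslant q+3$.
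\end{proof}

\section{Examples of maximal curves that are not subcovers}\label{sec:examples}

We begin with the Suzuki and Ree curves. For $\ell_0=2^s$ and $\ell=2\ell_0^2$, the Suzuki curve $\mathcal S_\ell$ is given by
\begin{equation}\label{eq:suzuki}
\eta^\ell+\eta=\xi^{\ell_0}(\xi^\ell+\xi).
\end{equation}
It has genus $\ell_0(\ell-1)$ and is maximal over $\mathbb{F}_{\ell^4}$~\cite{HS,HKT}. For $\ell_0=3^s$ and $\ell=3\ell_0^2$, the Ree curve $\mathcal R_\ell$ is given by
\begin{equation}\label{eq:ree}
\eta^\ell-\eta=\xi^{\ell_0}(\xi^\ell-\xi),\qquad \zeta^\ell-\zeta=\xi^{2\ell_0}(\xi^\ell-\xi).
\end{equation}
It has genus $\frac32\ell_0(\ell-1)(\ell+\ell_0+1)$ and is maximal over $\mathbb{F}_{\ell^6}$. The first equation alone defines a curve of genus $\frac32\ell_0(\ell-1)$~\cite{Ped,HKT}.

On both curves $\xi$ has a single pole $R$, of order $\ell$ and $\ell^2$ respectively. The auxiliary functions below are taken from~\cite{HS,Ped}, and their relations are studied in~\cite{ED}.

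\begin{thm}\label{thm:DL}
The curves $\mathcal S_\ell$ for $\ell\geqslant 32$ and $\mathcal R_\ell$ for $\ell\geqslant 27$ are not covered by any Hermitian curve, even over $k$.
\end{thm}
\begin{proof}
In both cases we apply Theorem~\ref{thm:criterion} with $t=\ell_0$, $f_1=\xi$ and $f_2=\eta$.

On $\mathcal S_\ell$, put $\zeta=\xi^{2\ell_0+1}+\eta^{2\ell_0}$ and $\omega=\xi\eta^{2\ell_0}+\zeta^{2\ell_0}$. Equation~\eqref{eq:suzuki} gives
\begin{equation}\label{eq:suzrel}
\omega=\xi\zeta+\eta^2,\qquad \zeta^{\ell_0}=\xi^{\ell_0+1}+\eta,\qquad \omega^{\ell_0}=\xi^{\ell_0}\eta+\zeta,
\end{equation}
and then
\[
\zeta^\ell+\zeta=\xi^{2\ell_0}(\xi^\ell+\xi),\qquad \omega^\ell+\omega=\eta^{2\ell_0}(\xi^\ell+\xi).
\]
So $\xi,\eta,\zeta,\omega$ have their only pole at $R$, with orders $\ell$, $\ell+\ell_0$, $\ell+2\ell_0$ and $\ell+2\ell_0+1$. Let $E$ be the pole divisor of $\omega$. Then $2g-2=(2\ell_0-2)\deg(E)$, and $2\ell_0-2\geqslant\ell_0^2/(\ell_0-1)$ for $\ell_0\geqslant 4$.

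The relations~\eqref{eq:suzrel} have degree at most $\ell_0+1$. Consider any solution of them in a field of characteristic $2$. Raising the first to the power $\ell_0$ and using the other two, we find $\zeta=\xi^{2\ell_0+1}+\eta^{2\ell_0}$. Substituting this into the second gives~\eqref{eq:suzuki}. Thus Theorem~\ref{thm:criterion} applies.

On $\mathcal R_\ell$, put
\[
\omega_1=\xi^{3\ell_0+1}-\eta^{3\ell_0},\qquad \omega_2=\xi\eta^{3\ell_0}-\zeta^{3\ell_0},\qquad \omega_3=\xi\zeta^{3\ell_0}-\omega_1^{3\ell_0}.
\]
From these definitions and~\eqref{eq:ree} we obtain
\begin{equation}\label{eq:reerel}
\begin{aligned}
\omega_1^{\ell_0}&=\xi^{\ell_0+1}-\eta,&\qquad \omega_2^{\ell_0}&=\xi^{\ell_0}\eta-\zeta,\\
\omega_3^{\ell_0}&=\xi^{\ell_0}\zeta-\omega_1,&\qquad \omega_3&=\eta^3-\xi^2\omega_1-\xi\omega_2.
\end{aligned}
\end{equation}
Moreover, $\omega_i^\ell-\omega_i$ equals $\xi^\ell-\xi$ times $\xi^{3\ell_0}$, $\eta^{3\ell_0}$ and $\zeta^{3\ell_0}$ for $i=1,2,3$ respectively. So $\xi,\eta,\zeta,\omega_1,\omega_2,\omega_3$ have their only pole at $R$, with orders
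\[
\ell^2,\quad \ell^2+\ell_0\ell,\quad \ell^2+2\ell_0\ell,\quad \ell^2+3\ell_0\ell,\quad \ell^2+3\ell_0\ell+\ell,\quad \ell^2+3\ell_0\ell+2\ell.
\]
Let $E$ be the pole divisor of $\omega_3$. Then
\[
2g-2=(3\ell_0-2)(\ell+1)(\ell+3\ell_0+1)>(3\ell_0-2)\deg(E),
\]
and $3\ell_0-2\geqslant\ell_0^2/(\ell_0-1)$ for $\ell_0\geqslant 3$.

For such $\ell_0$ the relations~\eqref{eq:reerel} have degree at most $\ell_0+1$. Consider any solution of them in a field of characteristic $3$. Raising the last to the power $\ell_0$ and using the other three, we find $\omega_1=\xi^{3\ell_0+1}-\eta^{3\ell_0}$. Substituting this into the first gives the first equation of~\eqref{eq:ree}, which defines a curve of positive genus. Thus Theorem~\ref{thm:criterion} applies again.
\end{proof}

The curve of Garcia and Stichtenoth~\cite{GS} has too small a genus for Corollary~\ref{cor:genus}. It can be treated directly with the monomial basis.

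\begin{example}\label{ex:GS}
Let $q=27$ and let $X$ be the curve $\eta^7=\xi^9-\xi$ of genus $24$. The functions $\xi$ and $\eta$ have a single pole $R$, which is rational, with orders $7$ and $9$. Suppose that $\varphi:\mathcal H_{27}\to X$ is a separable covering over $\Fq$ of degree $d$. Then $d\leqslant 15$ by~\eqref{eq:hurwitz}.

The divisor $\varphi^*R$ is stable under $\Phi$, so $28\varphi^*R$ is equivalent to $dH$ by Proposition~\ref{prop:tangent}. Hence, for $7i+9j\leqslant 28$, the pullback of the effective divisor $(\xi^i\eta^j)+28R$ is cut out by a form of degree $d$. The multiplicities $28-7i-9j$ at $R$ include $3,5,7,10$ and $21$. Let $\mu$ be the ramification index of a point above $R$. By Corollary~\ref{cor:gap}, none of $3\mu,5\mu,7\mu,10\mu,21\mu$ lies between $16$ and $26$. This excludes $\mu=1,\cdots,8$.

So $\mu\geqslant 9$, and there is only one point above $R$. It is rational, and we may assume that it is $P_\infty$. The pole order $7d$ of $\xi$ must then have the form $28i+27j$ with $i,j\geqslant 0$. As $9\leqslant d\leqslant 15$, this forces $d=12$. The pole orders of $\xi$ and $\eta$ are therefore $84$ and $108$. By Proposition~\ref{prop:basis}, $\xi$ is a cubic polynomial in $x,y$ whose coefficient $\beta$ of $x^3$ is nonzero, and $\eta$ is a quartic polynomial. The polynomial $\eta^7-\xi^9+\xi$ has degree at most $28$ and vanishes on $\mathcal H_{27}$. So there is an identity
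\[
\eta^7=\xi^9-\xi+\lambda(y^{28}-x^{27}-x)
\]
in the polynomial ring, with $\lambda\in k$. On the right side $x$ occurs only with the exponents $0,1,2,3,9,18,27$, and the coefficient of $x^3$ is $-\beta\neq 0$. Thus the degree in $x$ is $3$, $9$, $18$ or $27$. On the left side it is a multiple of $7$. This contradiction shows that $X$ is not covered by $\mathcal H_{27}$.
\end{example}

\begin{thm}\label{thm:list}
None of the curves in Theorem~\ref{thm:known} is covered by $\Hq$.
\end{thm}
\begin{proof}
We check the hypothesis of Corollary~\ref{cor:genus}. For the first two families,
\[
2g-(3q-4)=(\ell-2)\big((\ell+2)q-\ell^2-\ell-2\big)\geqslant 0.
\]
For the third, $2g=(\ell-2)q+\ell>3q$. For the fourth,
\[
2g-3q=\ell(\ell^3-4\ell^2-\ell+1),
\]
which is positive when $\ell\geqslant 5$. When $\ell=4$ we have $q=64$ and $2g-2=178$, and~\eqref{eq:genus} reads $12104>12090$. In all these cases a covering would give a Galois covering, contrary to Theorem~\ref{thm:known}. The remaining case $\ell=3$ is Example~\ref{ex:GS}.
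\end{proof}

\begin{cor}
Let $q=p^f\neq 8$, where $f$ is not a power of two. Then there is a maximal curve over $\Fq$ that is not covered by $\Hq$.
\end{cor}
\begin{proof}
Write $q=\ell^\nu$ with $\nu\geqslant 3$ odd, and take the first curve of Theorem~\ref{thm:known}.
\end{proof}

Our last example shows that the bound in Theorem~\ref{thm:galois} has the right order of magnitude.

\begin{example}
The function $xy$ on $\Hq$ has degree $2q+1$. It has a zero of order $q+2$ at $(0,0)$ and $q-1$ simple zeros. Hence it defines a separable covering of $\PP^1$ that is not Galois. So the least degree of a separable non-Galois covering from $\Hq$ over $\Fq$ is greater than $q/3+1$ and at most $2q+1$. We have not determined its exact value.
\end{example}

\begin{thebibliography}{99}

\bibitem{BM} P. Beelen and M. Montanucci, ``A new family of maximal curves,'' \emph{J. London Math. Soc.}, vol. 98, pp. 573--592, 2018.

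\bibitem{CK} M. Coppens and T. Kato, ``The gonality of smooth curves with plane models,'' \emph{Manuscripta Math.}, vol. 70, pp. 5--25, 1990.

\bibitem{DM} I. Duursma and K.-H. Mak, ``On maximal curves which are not Galois subcovers of the Hermitian curve,'' \emph{Bull. Braz. Math. Soc.}, vol. 43, pp. 453--465, 2012.

\bibitem{ED} A. Eid and I. Duursma, ``Smooth embeddings for the Suzuki and Ree curves,'' \emph{Contemp. Math.}, vol. 637, 2015.

\bibitem{FG} S. Fanali and M. Giulietti, ``Quotient curves of the GK curve,'' \emph{Adv. Geom.}, vol. 12, pp. 239--268, 2012.

\bibitem{GGS} A. Garcia, C. G\"uneri, and H. Stichtenoth, ``A generalization of the Giulietti--Korchm\'aros maximal curve,'' \emph{Adv. Geom.}, vol. 10, pp. 427--434, 2010.

\bibitem{GS} A. Garcia and H. Stichtenoth, ``A maximal curve which is not a Galois subcover of the Hermitian curve,'' \emph{Bull. Braz. Math. Soc.}, vol. 37, pp. 139--152, 2006.

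\bibitem{GSX} A. Garcia, H. Stichtenoth, and C. Xing, ``On subfields of the Hermitian function field,'' \emph{Compositio Math.}, vol. 120, pp. 137--170, 2000.

\bibitem{GK} M. Giulietti and G. Korchm\'aros, ``A new family of maximal curves over a finite field,'' \emph{Math. Ann.}, vol. 343, pp. 229--245, 2009.

\bibitem{GMQZ} M. Giulietti, M. Montanucci, L. Quoos, and G. Zini, ``On some Galois covers of the Suzuki and Ree curves,'' \emph{J. Number Theory}, vol. 189, pp. 220--254, 2018.

\bibitem{GMZ} M. Giulietti, M. Montanucci, and G. Zini, ``On maximal curves that are not quotients of the Hermitian curve,'' \emph{Finite Fields Appl.}, vol. 41, pp. 72--88, 2016.

\bibitem{HS} J. P. Hansen and H. Stichtenoth, ``Group codes on certain algebraic curves with many rational points,'' \emph{Appl. Algebra Engrg. Comm. Comput.}, vol. 1, pp. 67--77, 1990.

\bibitem{HKT} J. W. P. Hirschfeld, G. Korchm\'aros, and F. Torres, \emph{Algebraic Curves over a Finite Field}. Princeton University Press, 2008.

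\bibitem{HY} C. Hu and S. Yang, ``Multi-point codes over Kummer extensions,'' \emph{Des. Codes Cryptogr.}, vol. 86, pp. 211--230, 2018.

\bibitem{Jou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42. Birkh\"auser, 1983, Part I, Section 6.

\bibitem{KT} G. Korchm\'aros and F. Torres, ``Embedding of a maximal curve in a Hermitian variety,'' \emph{Compositio Math.}, vol. 128, pp. 95--113, 2001.

\bibitem{Lachaud} G. Lachaud, ``Sommes d'Eisenstein et nombre de points de certaines courbes alg\'ebriques sur les corps finis,'' \emph{C. R. Acad. Sci. Paris S\'er. I}, vol. 305, pp. 729--732, 1987.

\bibitem{Laz} R. Lazarsfeld, ``Lectures on linear series,'' in \emph{Complex Algebraic Geometry}, IAS/Park City Math. Ser. 3. Amer. Math. Soc., 1997.

\bibitem{MMP} H. Maharaj, G. L. Matthews, and G. Pirsic, ``Riemann-Roch spaces of the Hermitian function field with applications to algebraic geometry codes and low-discrepancy sequences,'' \emph{J. Pure Appl. Algebra}, vol. 195, pp. 261--280, 2005.

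\bibitem{MZ} M. Montanucci and G. Zini, ``Some Ree and Suzuki curves are not Galois covered by the Hermitian curve,'' \emph{Finite Fields Appl.}, vol. 48, pp. 175--195, 2017.

\bibitem{Ped} J. P. Pedersen, ``A function field related to the Ree group,'' in \emph{Coding Theory and Algebraic Geometry}, Lecture Notes in Math. 1518. Springer, 1992, pp. 122--131.

\bibitem{Rud} W. Rudin, ``Proper holomorphic maps and finite reflection groups,'' \emph{Indiana Univ. Math. J.}, vol. 31, pp. 701--720, 1982.

\bibitem{Sk} D. C. Skabelund, ``New maximal curves as ray class fields over Deligne--Lusztig curves,'' \emph{Proc. Amer. Math. Soc.}, vol. 146, pp. 525--540, 2018.

\bibitem{St} H. Stichtenoth, \emph{Algebraic Function Fields and Codes}, 2nd ed. Springer, 2009.

\bibitem{TTT} S. Tafazolian, A. Teher\'an-Herrera, and F. Torres, ``Further examples of maximal curves which cannot be covered by the Hermitian curve,'' \emph{J. Pure Appl. Algebra}, vol. 220, pp. 1122--1132, 2016.

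\bibitem{Web} S. M. Webster, ``On the mapping problem for algebraic real hypersurfaces,'' \emph{Invent. Math.}, vol. 43, pp. 53--68, 1977.

\bibitem{YH} S. Yang and C. Hu, ``Weierstrass semigroups from a tower of function fields attaining the Drinfeld-Vladut bound,'' arXiv:1911.04269, 2019.

\bibitem{ZZ} H. Zhang and C.-A. Zhao, ``Weierstrass semigroups at totally ramified places of degree one on generalized Kummer extensions,'' arXiv:2605.14583, 2026.

\end{thebibliography}

\end{document}
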